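# Effective quantum unique ergodicity for Hecke–Maass forms in the eigenvalue and level aspects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that every Hecke–Maass cusp form of eigenvalue $\lambda$ on the modular surface equidistributes, in phase space, at the rate $(\log\lambda)^{-\delta}$. The same holds for newforms on $\Gamma_0(q)$, uniformly in $q$, which answers a question of Nelson. The main tool is a sieve bound for shifted convolution sums that needs no Ramanujan hypothesis. As in the weak subconvexity theorem of Soundararajan and Thorner, that hypothesis is replaced by an average bound coming from Rankin–Selberg positivity.

## 1. Introduction

### 1.1. Results

Let $G=\mathrm{PSL}_2(\mathbb R)$, $K=\mathrm{PSO}(2)$ and $\Gamma=\mathrm{PSL}_2(\mathbb Z)$. Let $\mu$ be the Haar probability measure on $\Gamma\backslash G$. Fix a left-invariant Riemannian metric on $G$. For a function $\Psi$ on $\Gamma\backslash G$, put $\|\Psi\|=\sup|\Psi|+\operatorname{Lip}(\Psi)$.

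Let $f$ be a cuspidal Hecke–Maass newform on $\Gamma_0(q)$ of weight zero, trivial character and eigenvalue $\lambda=\frac14+t^2$. Put
$$T=2+|t|,\qquad Q=qT.$$
The representation of $G$ generated by $f$ in $L^2(\Gamma_0(q)\backslash G)$ has an orthonormal basis $(f_j)_{j\in\mathbb Z}$, where $f_j$ has weight $2j$ and $f_0=f$. Let $\varphi$ be any unit vector in the span of $\{f_j:|j|\le T\}$. Let $\nu_\varphi$ be the pushforward to $\Gamma\backslash G$ of the probability measure with density $|\varphi|^2$.

**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for all $q,f,\varphi$ as above and every bounded Lipschitz function $\Psi$,*
$$|\nu_\varphi(\Psi)-\mu(\Psi)|\ll\|\Psi\|(\log Q)^{-\delta}.$$
*The implied constant is absolute. It is effective if $f$ is not dihedral, and in particular whenever $q$ is squarefree.*

**Corollary 2.**

1. *Let $q=1$. For every bounded Lipschitz function $\Psi$ on $\Gamma\backslash\mathbb H$,*
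$$\int_{\Gamma\backslash\mathbb H}\Psi|f|^2\frac{dx\,dy}{y^2}=\frac3\pi\int_{\Gamma\backslash\mathbb H}\Psi\frac{dx\,dy}{y^2}+O\big(\|\Psi\|(\log\lambda)^{-\delta}\big).$$
2. *Let $q=1$. The microlocal lift $\omega_f(\Psi)=\sum_j\langle\Psi f_0,f_j\rangle$ satisfies $\omega_f(\Psi)=\mu(\Psi)+O(\|\Psi\|_{C^3}(\log\lambda)^{-\delta})$.*
3. *The mass of a Maass newform on $\Gamma_0(q)$, pushed forward to $\Gamma\backslash\mathbb H$, equidistributes as $q\to\infty$, uniformly in the eigenvalue.*

Our $\delta$ is computable but very small. We do not obtain a power saving.

### 1.2. Previous results

*Eigenvalue aspect.* Lindenstrauss [Li] and Soundararajan [So] proved the quantum unique ergodicity conjecture of Rudnick and Sarnak for Hecke–Maass forms on the modular surface. Their proof gives no rate. Rates were known in three situations:

- under unproved subconvexity or Lindelöf hypotheses [Wa, BHMWW, N2, Hum];
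- on average, or outside a sparse set of forms [LS, BTZ, Th];
- for dihedral forms, which do not occur in level one [Sa, HY].

To my knowledge, no unconditional rate valid for every form was known, however slow.

*Level aspect.* Holowinsky and Soundararajan [HS] obtained a logarithmic rate for holomorphic forms. Nelson [N1] and Nelson–Pitale–Saha [NPS] extended it to all levels. These proofs use Deligne's bound. Nelson [N1, §1.1] asked whether Corollary 2(3) holds for bounded eigenvalue, and identified the missing Ramanujan conjecture as the obstacle. It was known for sufficiently powerful levels, such as $p^n$ with $n\ge2$ [NPS]. For prime levels even the qualitative statement was open.

### 1.3. Method

We use the dichotomy of [HS]. If $L(1,\operatorname{ad}f)$ is not small, then the weak subconvexity bound of Soundararajan and Thorner [ST] suffices. Huang [Hua] used their bound in this way for holomorphic forms.

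If $L(1,\operatorname{ad}f)$ is small, Holowinsky's method [Ho] requires a bound for $\sum|\lambda_f(n)\lambda_f(n+h)|$ over $n$ of size about $Q$. Without the Ramanujan conjecture, not even a Chebyshev bound for $\lambda_f(p)^2$ is known in this range. The key idea of [ST] is that Rankin–Selberg positivity supplies substitutes for the Ramanujan conjecture that are uniform in the conductor. Applied to $\operatorname{Sym}^4f$, it gives
$$\sum_{p\le Q^{3/2}}\lambda_f(p)^8\frac{\log p}{p}\ll\log Q.$$

Our new ingredient, Theorem 3, shows that this logarithmic average suffices. We sort integers by their second largest prime factor. Convolving the two largest primes turns two $\ell^2$ bounds into the missing pointwise bound, in the spirit of [GHS]. This loses something when the second largest prime is small, but in that case the sieve gains more.

*Notation.* We write $\mathcal L=\log N$, and $A\lesssim B$ means $A\ll_\varepsilon\mathcal L^\varepsilon B$ for every $\varepsilon>0$. Also $d^\times y=dy/|y|$.

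## 2. Shifted convolution sums without a Ramanujan hypothesis

**Theorem 3.** *Fix $A\ge1$. Let $N$ be large and let $r\le\mathcal L^A$ be a positive integer. Let $g\ge0$ be multiplicative, extended by $g(-n)=g(n)$. Suppose that*

- **(H1)** $\sum_{p\le N}g(p)^8\frac{\log p}p\le A\mathcal L$ *and* $\sum_{p\le N}\frac{g(p)^2}p\le A\log\mathcal L$;
- **(H2)** $g(p^j)\le Ap^{j/9}$ *for $p\nmid r$ and $j\geq 1$;*
- **(H3)** $\sum_{j\ge1}g(p^j)^2p^{-j}\le A/p$ *for $p\mid r$, and* $\sum_{d\mid r^\infty}g(d)^2d^{-1/2}\le\mathcal L^A$.

*Put*
$$P=\exp\sum_{p\le N}\frac{g(p)^2-1}p,\qquad D=\sum_{p\le N}\frac{(g(p)-1)^2}p,\qquad\mathfrak S(h)=\exp\sum_{p\mid h}\frac{g(p)^2}p.$$
*Then, for $h\ne0$ and $N^{1/2}\le N_1,N_2\le N$,*
$$\sum_{\substack{m-n=h\\0<|m|\le N_1,\ 0<|n|\le N_2}}g(m)g(n)\lesssim(N_1N_2)^{1/2}\,\mathfrak S(h)\,P\,e^{-D/8}.$$

Here $P$ is the expected mean of $g^2$, and $e^{-D/8}$ is the saving. For squarefree levels we only need $r=1$.

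*Proof.* Constants may depend on $A$, and we may assume $|h|\le2N$. Put $u=(\log\mathcal L)^{3/2}$ and $z=N^{1/u}$, so that $z>r$. Hölder's inequality, (H1) and Mertens' estimates give
$$\sum_{z<p\le N}\frac{g(p)^4}p\ll(u\log u)^{1/2}=o(\log\mathcal L),\tag{2.1}$$
$$\sum_{p\le z}g(p)^2\frac{\log p}p\ll u^{1/4}\log z,\tag{2.2}$$
$$\sum_{R/2<\log p\le R}\frac{g(p)^4}p\ll(\mathcal L/R)^{1/2}\qquad(1\le R\le\mathcal L).\tag{2.3}$$
By (H2),
$$\sum_{j\ge2}\frac{g(p^j)^2+g(p^j)^4}{p^j}\ll p^{-10/9}\qquad(p\nmid r).\tag{2.4}$$
Also $\prod_{p\mid r}(1+O(1/p))\lesssim1$. In particular, $\sum_{n\le N}g(n)^2/n\ll\mathcal L^{A+1}$.

**Step 1: exceptional integers.** Write $|n|=n^\flat n^\sharp$, where $n^\flat$ is composed of primes $\le z$ and $n^\sharp$ of primes $>z$. Call $n$ *regular* if $n^\flat\le N^{1/20}$ and $n^\sharp$ is squarefree and greater than $1$. We claim that, for $N^{1/2}\le M\le N$,
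$$\sum_{n\le M,\ n\text{ not regular}}g(n)^2\ll_BM\mathcal L^{-B}\qquad\text{for every }B.\tag{2.5}$$

By Rankin's trick, (H1)–(H3) and (2.2), the integers with $n^\flat>N^{1/20}$ contribute at most
$$Me^{-u/20}\sum_{n\le N}\frac{g(n)^2}n(n^\flat)^{1/\log z}\ll M\mathcal L^{2A}e^{-u/20+O(u^{1/4})}.$$
By (2.4), those with $n^\sharp$ not squarefree contribute $O(M\mathcal L^{A+1}z^{-1/9})$. The remaining irregular integers are at most $N^{1/20}$, and they contribute $O(N^{1/20}\mathcal L^{A+1})$. This proves (2.5).

For every $x\ge0$ we have
$$x^2-1-\tfrac18(x-1)^2\ \ge\ \max\Big(-\tfrac98,\ \tfrac12x^2+x-\tfrac32\Big).\tag{2.6}$$
Hence $Pe^{-D/8}\gg\mathcal L^{-9/8}$. By (2.5) and Cauchy–Schwarz, we may therefore restrict to regular $m$ and $n$.

For regular $n$, let $p_1(n)>z$ be its largest prime factor. Let $p_2(n)$ be the largest prime factor of $|n|/p_1(n)$, with $p_2(n)=1$ if $|n|$ is prime. The *type* of $n$ is the least $R\in\{1,2,4,\dots\}$ with $\log p_2(n)\le R$. Since $p_2(n)\le N^{1/2}$, we have $R\le\mathcal L$, so there are $O(\log\mathcal L)$ types. Put
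$$w(n)=g(n^\flat)^2g(n^\sharp)^4,\qquad P_i(R)=\exp\sum_{p\le e^R}\frac{g(p)^i}p\quad(i=1,2).$$
The function $w$ is multiplicative.

**Step 2: convolving the two largest primes.** We claim that, for $M\le N$,
$$\sum_{n\le M,\ n\text{ of type }R}w(n)\lesssim\frac M{\mathcal L}\Big(\frac{\mathcal L}R\Big)^{3/4}P_2(R).\tag{2.7}$$

Write $n=n_0dp$, where $p=p_1(n)$ and $d$ is the full power of $p_2(n)$ in $n$ (with $d=1$ if $n$ is prime). The three factors are pairwise coprime, and all primes dividing $n_0$ are at most $e^R$. Let $d$ range over the values that occur in type $R$, and $p$ over the primes in $(z,N]$. For integers $i,j\ge0$ set
$$\alpha_i=\sum_{e^i\le d<e^{i+1}}\frac{w(d)}d,\qquad\beta_j=\sum_{e^j\le p<e^{j+1}}\frac{w(p)}p.$$
Applying Cauchy–Schwarz for each value of $i+j$, we get for all $x>0$
$$\sum_{dp\le x}w(d)w(p)\ll\sum_{i+j\le\log x}e^{i+j}\alpha_i\beta_j\ll x\|\alpha\|_2\|\beta\|_2.\tag{2.8}$$
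Chebyshev's bound gives $\sum_{e^j\le p<e^{j+1}}1/p\ll1/(j+1)$. Hence, by Cauchy–Schwarz and (H1),
$$\|\beta\|_2^2\ll\sum_{z<p\le N}\frac{g(p)^8}{p\log p}\ll\frac{\mathcal L}{(\log z)^2}\lesssim\frac1{\mathcal L}.$$

We split $\alpha$ into four parts, according to the nature of $d$.

- Primes $d>z$ give $\ell^2$ norm at most $\|\beta\|_2\lesssim\mathcal L^{-1/2}$.
- Primes $d\le z$ give $\ell^2$ norm $\ll R^{-1/2}(\mathcal L/R)^{1/4}$, by the same argument and (2.3).
- Higher powers of primes not dividing $r$ give $\ell^1$ norm $\ll e^{-R/18}\ll R^{-1/2}$, by (2.4).
- The value $d=1$ and higher powers of primes dividing $r$ occur only if $R\ll\log\mathcal L$. By (H3), they give $\ell^1$ norm $\lesssim1\lesssim R^{-1/2}$.

Thus $\|\alpha\|_2\lesssim\mathcal L^{-1/2}(\mathcal L/R)^{3/4}$. Now apply (2.8) with $x=M/n_0$. Since $\sum_{n_0}w(n_0)/n_0\lesssim P_2(R)$ by (2.1), (2.4) and (H3), we obtain (2.7).

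**Step 3: the sieve.** Let $\sum^{R,R'}$ denote the sum over the pairs $(m,n)$ in the theorem for which $m$ has type $R$ and $n$ has type $R'$. We claim that
$$\sum\nolimits^{R,R'}g(m^\flat)g(n^\flat)\lesssim(N_1N_2)^{1/2}\,\mathfrak S(h)\,\frac{P_1(R)P_1(R')}{\mathcal L^2}.\tag{2.9}$$

Fix $a=m^\flat$ and $b=n^\flat$. Then $a$ is $e^R$-smooth, $b$ is $e^{R'}$-smooth, and $\gcd(a,b)\mid h$. The integer $m$ lies in an interval of length $2(N_1N_2)^{1/2}\ge N^{1/2}$, and in one residue class modulo $\operatorname{lcm}(a,b)\le N^{1/10}$. It avoids the two classes $0$ and $h$ modulo each prime $p\le z$ with $p\nmid abh$. By Brun's upper bound sieve, the number of such $m$ is
$$\ll\frac{(N_1N_2)^{1/2}}{\operatorname{lcm}(a,b)}\prod_{\substack{2<p\le z\\p\nmid abh}}\Big(1-\frac2p\Big)\lesssim\frac{(N_1N_2)^{1/2}}{\operatorname{lcm}(a,b)\,\mathcal L^2}.$$
Here we used $\prod_{p\mid abh}(1-1/p)^{-1}\ll\log\mathcal L$.

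The sum of $g(a)g(b)/\operatorname{lcm}(a,b)$ over admissible $a,b$ is bounded by an Euler product over $p\le z$. By (H2), its factor at $p\nmid r$ is at most
$$1+(1_{p\le e^R}+1_{p\le e^{R'}})\frac{g(p)}p+1_{p\mid h}\frac{g(p)^2}p+O(p^{-14/9}).$$
For $p\mid r$, put $\gamma_i=g(p^i)p^{-i/2}$. The factor is then at most $\sum_{i,j\ge0}\gamma_i\gamma_jp^{-|i-j|/2}$, which is $1+O(1/p)$ by Cauchy–Schwarz and (H3). This proves (2.9).

**Step 4: interpolation.** We have
$$g(m)g(n)=w(m)^{1/4}\,w(n)^{1/4}\,\big(g(m^\flat)g(n^\flat)\big)^{1/2}.$$
Hölder's inequality, (2.7) and (2.9) give
$$\sum\nolimits^{R,R'}g(m)g(n)\lesssim(N_1N_2)^{1/2}\,\mathfrak S(h)\,\big(B(R)B(R')\big)^{1/2},$$
where $B(R)=\mathcal L^{-9/8}R^{-3/8}P_2(R)^{1/2}P_1(R)$. By Mertens' theorem,
$$\log B(R)=\sum_{p\le e^R}\frac{\frac12g(p)^2+g(p)-\frac32}p-\frac98\sum_{e^R<p\le N}\frac1p+O(1).$$
So (2.6) gives $B(R)\ll Pe^{-D/8}$. Summing over the types completes the proof. ∎

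## 3. Automorphic preliminaries

From now on $Q$ is large, since otherwise Theorem 1 is trivial. We put $N=Q^{3/2}$ and $\nu=\nu_\varphi$. We write
$$q=\prod_pp^{e_p},\qquad r=\prod_{e_p\ge2}p^{e_p},\qquad[x,y]=\begin{pmatrix}y&x\\0&1\end{pmatrix},\qquad a(y)=[0,y].$$
In the coordinates $[x,y]k$ we have $d\mu=\frac3\pi y^{-2}dx\,dy\,dk$. Compact groups carry probability measure.

We lift $\varphi$ to a factorizable vector on $\mathrm{PGL}_2(\mathbb A)$. Its Whittaker function at $p$ is the newvector $W_p$, normalized by $W_p(1)=1$. With $K_p=\mathrm{PGL}_2(\mathbb Z_p)$, put
$$\Omega_p(j)=\int_{K_p}|W_p(a(p^j)\kappa)|^2\,d\kappa.$$

### 3.1. Quoted results

All $L$-functions are finite parts, and $C(\cdot)$ denotes the analytic conductor.

**(A)** [Ki, BB] The local exponents of cusp forms on $\mathrm{GL}_2$ are at most $7/64$. In particular $|\operatorname{Im}t|\le7/64$ and $\lambda_f(p^j)\ll p^{j/9}$.

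**(B)** [GJ, Ki, KS] The lifts $\operatorname{ad}f$ and $\operatorname{Sym}^4f$ are isobaric sums of unitary cuspidal representations. These are unramified outside $q$ and have conductor $Q^{O(1)}$. The lift $\operatorname{ad}f$ is cuspidal unless $f$ is dihedral, and any $\mathrm{GL}_1$ constituent of it is a nontrivial quadratic character.

**(C)** [ST, Lemmas 2.1, 2.3 and (1.9)] Let $\Pi$ be unitary cuspidal on $\mathrm{GL}_m$ with $m\le5$. For $0<\alpha\le1$,
$$\sum_{p\text{ unramified}}\frac{|\lambda_\Pi(p)|^2\log p}{p^{1+\alpha}}+\Big|\frac{L'}L(1+\alpha,\Pi)\Big|\ll\frac1\alpha+\log C(\Pi).$$

**(D)** [ST, Corollary 2.7] Let $\delta_0=10^{-20}$. Let $\Pi$ be unitary cuspidal on $\mathrm{GL}_m$ with $m\le3$, and $\Pi'$ unitary cuspidal on $\mathrm{GL}_2$. Then
$$L(\tfrac12,\Pi)\ll\frac{C(\Pi)^{1/4}}{(\log eC(\Pi))^{\delta_0}},\qquad L(\tfrac12,\Pi\times\Pi')\ll\frac{|L(\frac32,\Pi\times\Pi')|^2\,C(\Pi\times\Pi')^{1/4}}{(\log eC(\Pi\times\Pi'))^{\delta_0}}.$$

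**(E)** [IK, §5.12; HL; HR; Ba] There is an effective absolute $c>0$ with the following property. For each cuspidal constituent $\Pi$ of $\operatorname{ad}f$, the function $L(s,\Pi)$ has no zero in $|s-1|\le c/\mathcal L$, except possibly one simple real zero when $\Pi$ is a quadratic character.

**(F)** [Ic] Let $\Pi'$ be a cuspidal representation of $\mathrm{PGL}_2(\mathbb A)$ of level one. Let $\Phi\in L^2(\Gamma\backslash G)$ be a unit weight vector in $\Pi'$. Then
$$|\nu(\Phi)|^2=c_0\,\frac{L(\frac12,\Pi')\,L(\frac12,\operatorname{ad}f\times\Pi')}{L(1,\operatorname{ad}\Pi')\,L(1,\operatorname{ad}f)^2}\,I_\infty\prod_{p\mid q}I_p^*.$$
Here $c_0$ is absolute, the $I_p^*$ are the normalized local Ichino integrals, and
$$I_\infty=\int_{\mathrm{PGL}_2(\mathbb R)}|\langle\xi\varphi,\varphi\rangle|^2\langle\xi\Phi,\Phi\rangle\,d\xi.$$

**(G)** If $e_p=1$, then $I_p^*=1/p$ [N1, Lemma 4.4], and $\operatorname{ad}f$ has local conductor $p^2$. If $e_p\ge2$, then the local conductor is at most $p^{e_p+1}$, and
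$$\sum_j\Omega_p(j)p^{j/2}\ll e_p\,p^{-e_p/2},\qquad I_p^*\ll e_p^2\,p^{-e_p+7e_p/32}.$$
These are the conductor bound and the "local Lindelöf" bounds of [NPS, §§1.4–1.6, §2], combined with (A). They are purely local statements, so they apply to Maass forms. In particular, the arithmetic conductor of $\operatorname{ad}f$ is at most $q^2r^{-1/2}$.

### 3.2. The multiplicative function

Following [NPS], we average the squared Fourier coefficients over all cusps. For $b\in p^{e_p}\mathbb Z_p$ and $\kappa\in K_p$, the matrix $\kappa^{-1}[b,1]\kappa$ fixes $W_p$. Hence $\Omega_p(j)=0$ for $j<-e_p$. Define a multiplicative function $g\ge0$ and its Dirichlet series by
$$\frac{g(p^i)^2}{p^i}=\frac{\Omega_p(i-e_p)}{\Omega_p(-e_p)},\qquad Z(s)=\sum_{n\ge1}\frac{g(n)^2}{n^s}=\prod_pZ_p(s).$$

Recall that $|W_p(a(p^j))|^2=\lambda_f(p^j)^2p^{-j}$. Thus $g(p^i)=|\lambda_f(p^i)|$ for $p\nmid q$.

Now let $p\mid q$. The elements $\kappa\in K_p$ with unit lower left entry have measure $p/(p+1)$. For these, the Atkin–Lehner relation gives $|W_p(a(y)\kappa)|=|W_p(a(p^{e_p}y))|$.

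If $e_p=1$, the remaining $\kappa$ fix $W_p$, and $\lambda_f(p^j)^2=p^{-j}$. This gives
$$g(p^i)^2=(p+1)p^{-i}\qquad(i\ge1).$$

If $e_p\ge2$, then $W_p(a(y))$ is the indicator function of $\mathbb Z_p^\times$. Invariance of the Kirillov norm gives $\sum_j\Omega_p(j)=1$, while $\Omega_p(-e_p)\ge p/(p+1)$. Together with (G), this gives
$$\sum_{i\ge1}\frac{g(p^i)^2}{p^i}\le\frac1p,\qquad Z_p(\tfrac12)\ll e_p\qquad(p\mid r).\tag{3.1}$$

So (H2) holds with an absolute constant, and $g(p)^2\le3/2$ for $p\mid q$. For $p\nmid r$ the formulas above give $Z_p(s)=(1+p^{-s})L_p(s,\operatorname{ad}f)$. Hence
$$Z(s)=\frac{\zeta(s)L(s,\operatorname{ad}f)}{\zeta(2s)}\prod_{p\mid r}Z_p^*(s).\tag{3.2}$$
By (A) and (3.1), we have $Z_p^*(s)\asymp1$ for real $s\ge1$, and $Z_p^*(s)\ll e_p$ for $\operatorname{Re}s\ge\frac12$. We shall use that $\prod_{p\mid r}O(e_p)\ll_\varepsilon r^\varepsilon$.

Finally, for $p\nmid q$ we have $\lambda_f(p)^4=2+3\lambda_{\operatorname{ad}f}(p)+\lambda_{\operatorname{Sym}^4f}(p)$. Square this identity, and apply (C) with $\alpha=1/\mathcal L$ to each constituent in (B). This gives
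$$\sum_{p\le N}g(p)^8\frac{\log p}p\ll\mathcal L.\tag{3.3}$$
From now on, $P$ and $D$ are the quantities of Theorem 3 for this function $g$.

### 3.3. The archimedean Whittaker function

Let $W(y,k)$ be the archimedean Whittaker function of $\varphi$ at $a(y)k$. Normalize it so that $\int_{\mathbb R^\times}|W(y,k)|^2d^\times y=1$; this integral does not depend on $k\in K$. Put
$$M(\sigma)=\int_K\int_{\mathbb R^\times}|W(y,k)|^2|y|^\sigma\,d^\times y\,dk.$$

**Lemma 4.** *For $-\frac12\le\sigma\le2$ we have $M(\sigma)\ll T^\sigma$.*

*Proof.* By orthogonality of the characters of $K$, we may assume that $\varphi=f_j$ with $|j|\le T$. The generator of the group $\{[x,1]\}$ acts in the Kirillov model as multiplication by $2\pi iy$. It is a fixed linear combination of the raising, lowering and weight operators, and each of these sends $f_j$ to a vector of norm $O(T)$. So $M(2)\ll T^2$. Since $M(0)=1$, Hölder's inequality handles $0\le\sigma\le2$.

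On each half-line, $W(y,1)$ is a multiple of the real Whittaker function $W_{b,it}(4\pi|y|)$ with $b=\pm j$. Write this function as $|y|^{1/2}X(v)$, where $v=\log|y|$. Whittaker's equation becomes
$$X''=(U-t^2)X,\qquad U=4\pi^2e^{2v}-4\pi be^v.$$
Therefore $(X^2)'''=4(U-t^2)(X^2)'+2U'X^2$. Multiply by $e^{v/2}$ and integrate by parts. The boundary terms vanish because $|\operatorname{Im}t|<1/4$, and we get
$$\big(\tfrac1{16}+t^2\big)\int_{\mathbb R}X^2e^{v/2}\,dv=\int_{\mathbb R}(U+U')X^2e^{v/2}\,dv.$$
By (A), $\frac1{16}+t^2\gg T^2$. Hence
$$T^2M(-\tfrac12)\ll M(\tfrac32)+TM(\tfrac12)\ll T^{3/2}.$$
Hölder's inequality gives the remaining values of $\sigma$. ∎

### 3.4. Fourier coefficients of the density

We have $d\nu=F\,d\mu$, where $F(\xi)$ is the average of $|\varphi(\xi\kappa)|^2$ over $\kappa\in\prod_pK_p$, scaled so that $\mu(F)=1$. Put
$$F_\ell(y,k)=\int_0^1F([x,y]k)e^{-2\pi i\ell x}\,dx.$$
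The Whittaker expansion says that $\varphi([x,y]k\kappa)$ is a constant multiple of
$$\sum_{n\ne0}W(ny/q,k)\,e^{2\pi inx/q}\prod_pW_p(a(n/q)\kappa_p).$$
By Cauchy–Schwarz in $\kappa$, there is therefore a constant $c_f>0$ such that
$$|F_\ell(y,k)|\le c_f\sum_{\substack{m-n=q\ell\\mn\ne0}}\frac{g(m)g(n)}{|mn|^{1/2}}\,\big|W(my/q,k)\,W(ny/q,k)\big|,\tag{3.4}$$
with equality when $\ell=0$.

Let $\chi_j$ be the character of $K$ of weight $2j$. Let $E_j(\cdot,s)$ be the Eisenstein series on $\Gamma\backslash G$ formed from $y^s\chi_j(k)$. Unfolding and analytic continuation give, for $\frac12\le\operatorname{Re}s\le2$,
$$\nu(E_j(\cdot,s))=\frac3\pi c_f\,q^{s-1}Z(s)\int_K\int_{\mathbb R^\times}|W(y,k)|^2\chi_j(k)|y|^{s-1}\,d^\times y\,dk.\tag{3.5}$$
Taking $j=0$ and residues at $s=1$ shows that $c_f^{-1}=\operatorname{Res}_{s=1}Z(s)$.

**Lemma 5.** *We have $P\gg1/\mathcal L$, and*
$$c_f+\frac1{L(1,\operatorname{ad}f)}\ll_\varepsilon\frac{r^\varepsilon}P,\qquad c_f\,Z(1+1/\mathcal L)\ll_\varepsilon r^\varepsilon\mathcal L.$$

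*Proof.* The first claim follows from $g(p)^2\ge0$. Put $\sigma_1=1+1/\mathcal L$. We have $\sum_pg(p)^4/p^2\ll1$, and (3.3) gives $\sum_{p\le N}g(p)^2(\log p)/p\ll\mathcal L$. Hence
$$Z(\sigma_1)\gg\exp\sum_{p\le N}g(p)^2p^{-\sigma_1}\gg\mathcal LP.$$
By (3.2), we have $Z(\sigma_1)\ll r^\varepsilon\mathcal L\,L(\sigma_1,\operatorname{ad}f)$ and $c_f\ll r^\varepsilon/L(1,\operatorname{ad}f)$. So it suffices to prove
$$L(\sigma_1,\operatorname{ad}f)\ll r^\varepsilon L(1,\operatorname{ad}f).\tag{3.6}$$

For $1\le\sigma\le\sigma_1$, the Hadamard product gives
$$\frac{L'}L(\sigma,\operatorname{ad}f)=\sum_\rho\operatorname{Re}\frac1{\sigma-\rho}+O(\mathcal L).$$
The sum runs over the nontrivial zeros and has nonnegative terms. At $\sigma=\sigma_1$ it is $O(\mathcal L)$, by (C). If $|1-\rho|>c/\mathcal L$, then $\operatorname{Re}\frac1{\sigma-\rho}\ll\operatorname{Re}\frac1{\sigma_1-\rho}$. Integrating over $\sigma$, we find
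$$\frac{L(\sigma_1,\operatorname{ad}f)}{L(1,\operatorname{ad}f)}\ll\prod_\beta\frac{\sigma_1-\beta}{1-\beta},$$
where $\beta$ runs over the at most three exceptional zeros allowed by (E).

Such zeros occur only for dihedral $f$. A dihedral form has no Steinberg component, so $q=r$, and the relevant characters have conductor at most $r^2$. Siegel's theorem then gives $1-\beta\gg_\varepsilon r^{-\varepsilon}$, and (3.6) follows. ∎

This appeal to Siegel's theorem is the only ineffective step in the paper.

## 4. The bound from weak subconvexity

In §§4–5 we assume, as we may, that $\|\Psi\|\le1$ and $\mu(\Psi)=0$.

The orthogonal complement of the constants in $L^2(\Gamma\backslash G)$ has a spectral basis consisting of the cuspidal weight vectors $\Phi$ of (F) and the Eisenstein series $\Phi=E_j(\cdot,\frac12+i\tau)$. If $\Phi$ has weight $2j$ and spectral parameter $\tau$, put $S_\Phi=2+|j|+|\tau|$. Each $\Phi$ is an eigenfunction of a fixed left-invariant elliptic operator, with eigenvalue $\asymp S_\Phi^2$. The spectral measure $d\Phi$ of the set $\{S_\Phi\le S\}$ is $S^{O(1)}$.

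For $0<\varrho\le1$, let $\Psi_\varrho$ be the right convolution of $\Psi$ with a smooth approximate identity of radius $\varrho$. Then $\mu(\Psi_\varrho)=0$ and $\Psi_\varrho=\Psi+O(\varrho)$. Derivatives of $\Psi_\varrho$ of order $i$ are $O_i(\varrho^{-i})$. By Cauchy–Schwarz and Parseval,
$$\int|\langle\Psi_\varrho,\Phi\rangle|\,S_\Phi^B\,d\Phi\ll_B\varrho^{-O_B(1)}.\tag{4.1}$$

The constant term of each $\Phi$ has modulus at most $2y^{1/2}$. So the constant term of $\Psi$ is $O(\varrho+y^{1/2}\varrho^{-O(1)})$. Optimizing $\varrho$ gives the classical equidistribution of closed horocycles: for some absolute $0<\delta_1\le\frac14$,
$$\int_0^1\Psi([x,y]k)\,dx\ll y^{\delta_1}\qquad(0<y\le1).\tag{4.2}$$

**Proposition 6.** *Put $\Theta=r^{-1/100}\mathcal L^{-\delta_0/2}P^{-1}$. Then $\nu(\Psi)\ll\Theta^{\delta_2}$ for some absolute $\delta_2>0$.*

*Proof.* It suffices to show that
$$\nu(\Phi)\ll S_\Phi^{O(1)}\,\Theta.\tag{4.3}$$
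Indeed, Parseval and (4.1) then give $\nu(\Psi)\ll\varrho+\varrho^{-O(1)}\Theta$, and we optimize $\varrho$.

*Cuspidal $\Phi$.* We bound $I_\infty$ as in [MV, Lemma 3.4.2] and [N2]. In level one, $\Pi'_\infty$ is tempered. So by [CHH],
$$|\langle\xi\Phi,\Phi\rangle|\ll\int_K|y(k\xi)|^{1/2}\,dk,$$
where $y(\cdot)$ is the Iwasawa coordinate. Consequently
$$I_\infty\ll\int_{K^2}\int_{\mathbb R^\times}\int_{\mathbb R}\big|\langle[x,y]k_2\varphi,k_1\varphi\rangle\big|^2\,|y|^{-1/2}\,dx\,d^\times y\,dk_1\,dk_2.$$
The inner product equals $\int e^{2\pi ixv}\,W(yv,k_2)\overline{W(v,k_1)}\,d^\times v$. By Plancherel's theorem in $x$, the right side is $M(-\frac12)^2$. Lemma 4 therefore gives $I_\infty\ll1/T$.

By (G), we have $\prod_{p\mid q}I_p^*\ll q^{-1}r^{7/32+\varepsilon}$ and $C(\operatorname{ad}f\times\Pi')\ll Q^4r^{-1}S_\Phi^6$. Apply (D) to each constituent of $\operatorname{ad}f$. The values at $3/2$ are bounded, because the local exponents are at most $21/64$. Since $\prod_i\log(eC_i)\ge\log(e\prod_iC_i)$ for $C_i\ge1$, and $C^{1/4}(\log eC)^{-\delta_0}$ is increasing, we obtain
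$$L(\tfrac12,\operatorname{ad}f\times\Pi')\ll S_\Phi^{O(1)}\,Q\,r^{-1/4}\mathcal L^{-\delta_0}.$$
Also $L(\frac12,\Pi')/L(1,\operatorname{ad}\Pi')\ll S_\Phi^{O(1)}$, by convexity and [HL]. Now (F) and Lemma 5 give
$$|\nu(\Phi)|^2\ll S_\Phi^{O(1)}\,r^{-1/32+\varepsilon}\mathcal L^{-\delta_0}P^{-2},$$
which implies (4.3).

*Eisenstein $\Phi$.* The twist $\operatorname{ad}f\otimes|\det|^{i\tau}$ has conductor $\ll Q^2r^{-1/2}S_\Phi^3$. By (3.5), (3.2), Lemma 4, (D) and Lemma 5,
$$\nu(\Phi)\ll S_\Phi^{O(1)}\,c_f\,r^\varepsilon Q^{-1/2}\,|L(\tfrac12+i\tau,\operatorname{ad}f)|\ll S_\Phi^{O(1)}\,r^{-1/8+2\varepsilon}\mathcal L^{-\delta_0}P^{-1}.$$
This again implies (4.3). ∎

## 5. The bound from the sieve

Put $\eta=\delta_0/4$ and $Y=\mathcal L^{\eta^2/100}$. Throughout this section we assume that
$$r\le\mathcal L^{100},\qquad P\le\mathcal L^{-\eta}.\tag{5.1}$$
Then $\sum_{p\le N}g(p)^2/p\le\log\mathcal L+O(1)$. Together with §3.2, this verifies (H1)–(H3) with an absolute $A$. Since $1-x^2\le2(1-x)$, Cauchy–Schwarz gives
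$$\eta\log\mathcal L\le\sum_{p\le N}\frac{1-g(p)^2}p\le2D^{1/2}(\log\mathcal L+O(1))^{1/2}.$$
Therefore
$$e^{-D/8}\ll\mathcal L^{-\eta^2/32}\le Y^{-3}.\tag{5.2}$$

**Lemma 7.** *For $0<|\ell|\le Y^2$,*
$$\int_K\int_{1/Y}^{2/Y}|F_\ell(y,k)|\,d^\times y\,dk\lesssim Y^{-3}.$$

*Proof.* Put $\vartheta(x)=\min\big(\frac x{QY},\frac{QY}x\big)^{1/4}$. Lemma 4 with $\sigma=\pm\frac12$ gives
$$\int_K\int_{1/Y}^{2/Y}|W(ny/q,k)|^2\,d^\times y\,dk\ll\vartheta(|n|)^2.$$
By (3.4), Cauchy–Schwarz and dyadic decomposition, the integral in the lemma is
$$\ll\sum_{N_1,N_2\in\{1,2,4,\dots\}}\vartheta(N_1)\vartheta(N_2)\,\frac{c_f\,\Sigma(N_1,N_2)}{(N_1N_2)^{1/2}},\tag{5.3}$$
where $\Sigma(N_1,N_2)$ is the sum in Theorem 3 with $h=q\ell$.

We have $\mathfrak S(q\ell)\lesssim1$, because
$$\sum_{p\mid q\ell}\frac{g(p)^2}p\ll\sum_{p\mid q}\frac1p+\sum_{p\mid\ell}p^{-7/9}\ll\log\log\mathcal L+(\log\mathcal L)^{2/9}.$$
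Suppose that $N_1$ and $N_2$ both lie in $[N^{1/2},N]=[Q^{3/4},Q^{3/2}]$. Then Theorem 3, Lemma 5 and (5.2) bound the fraction in (5.3) by $\lesssim c_fPe^{-D/8}\lesssim Y^{-3}$. The dyadic sum of $\vartheta$ is $O(1)$, so these terms are acceptable.

In the other ranges we use Cauchy–Schwarz and the bound $\sum_{n\le x}g(n)^2\le x^{1+1/\mathcal L}Z(1+1/\mathcal L)$. By Lemma 5, the fraction is $\lesssim\mathcal L(N_1N_2)^{1/(2\mathcal L)}$. By the decay of $\vartheta$, these ranges contribute $\lesssim\mathcal LQ^{-1/16}$. ∎

For $\xi\in\Gamma\backslash G$, put $\operatorname{ht}(\xi)=\max_{\gamma\in\Gamma}y(\gamma\xi)$. The next lemma is a variant, uniform in $q$, of Soundararajan's non-escape of mass theorem [So].

**Lemma 8.** *With $H=Y^{1/2}$, we have $\nu(\operatorname{ht}>H)\lesssim H^{-1/2}$.*

*Proof.* By (3.4) with $\ell=0$, for every $H'\ge1$ we have
$$\nu(\operatorname{ht}>H')=\sum_{n\ge1}g(n)^2V(nH'),\qquad V(x)=\frac{3c_f}{\pi q}\int_K\int_{|y|>x/q}|W(y,k)|^2\,\frac{d^\times y}{|y|}\,dk.$$
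The function $V$ is decreasing, and $\sum_ng(n)^2V(n)\le1$. Lemma 4 with $\sigma=1/\mathcal L$ gives $V(x)\ll c_f\,x^{-1-1/\mathcal L}$.

Let $\mathcal S$ be the set of primes $p\le H^{1/2}$ with $p\nmid r$, so that $|\mathcal S|\gg H^{1/2}/\log H$. Let $\omega(n)$ be the number of primes of $\mathcal S$ dividing $n$, and put $J=10\log\mathcal L$.

Since $2Z_p-1\le Z_p^2$, the integers with $\omega(n)>J$ contribute
$$\ll2^{-J}c_f\sum_n\frac{2^{\omega(n)}g(n)^2}{n^{1+1/\mathcal L}}\le2^{-J}c_f\,Z(1+1/\mathcal L)\prod_{p\in\mathcal S}Z_p(1)\lesssim2^{-J}\mathcal L^2\ll\mathcal L^{-1}.$$

For each $p\in\mathcal S$, choose $p^*\in\{p,p^2\}$ with $g(p^*)\ge\frac12$. This is possible because $\lambda_f(p^2)=\lambda_f(p)^2-1$ for $p\nmid q$, while $g(p)>1$ if $e_p=1$. For $p\nmid n$, the inequality $p^*\le H$ gives
$$g(n)^2V(nH)\le4\,g(np^*)^2V(np^*).$$
Sum this over all $n$ with $\omega(n)\le J$, and over the at least $|\mathcal S|-J$ primes $p\in\mathcal S$ not dividing $n$. Each integer occurs as $np^*$ at most $J+1$ times. Hence these $n$ contribute at most
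$$\frac{4(J+1)}{|\mathcal S|-J}\lesssim H^{-1/2}.\qquad∎$$

**Proposition 9.** *Under (5.1), we have $\nu(\Psi)\lesssim Y^{-\delta_1}$.*

*Proof.* We use Holowinsky's unfolding [Ho]. Fix a nonnegative $\phi\in C_c^\infty((1,2))$ with $\frac3\pi\int\phi(y)y^{-2}dy=1$. Set
$$\mathcal E(\xi)=\frac1Y\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\phi\big(Y\,y(\gamma\xi)\big).$$
Only $O(Y)$ cosets have $y(\gamma\xi)>1/Y$ [Iw, Lemma 2.10], so $\mathcal E\ll1$. Apply Mellin inversion and shift the contour to $\operatorname{Re}s=\frac12$. The standard bound $E_0(\xi,\frac12+i\tau)\ll\operatorname{ht}(\xi)^{1/2}(2+|\tau|)^{O(1)}$ then gives
$$\mathcal E=1+O\big((\operatorname{ht}/Y)^{1/2}\big).$$
Splitting at height $Y^{1/2}$ and using Lemma 8, we obtain
$$|\nu(\Psi)-\nu(\Psi\mathcal E)|\le\nu(|\mathcal E-1|)\lesssim Y^{-1/4}.\tag{5.4}$$

Unfolding gives
$$\nu(\Psi\mathcal E)=\frac3\pi\int_K\int_{1/Y}^{2/Y}\frac{\phi(Yy)}{Yy}\int_0^1(\Psi F)([x,y]k)\,dx\,d^\times y\,dk.\tag{5.5}$$
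For $y\asymp1/Y$, the periodic function $x\mapsto\Psi([x,y]k)$ has Lipschitz constant $O(Y)$. Its Fejér mean of degree $\lfloor Y^2\rfloor$ therefore approximates it uniformly to within $O(Y^{-1}\log Y)$. The coefficients of this trigonometric polynomial have modulus at most $1$, and its constant coefficient is $O(Y^{-\delta_1})$ by (4.2). Since $F\ge0$, the $x$-integral in (5.5) is
$$\ll Y^{-\delta_1}F_0(y,k)+\sum_{0<|\ell|\le Y^2}|F_\ell(y,k)|.$$
The first term contributes $O(Y^{-\delta_1}\nu(\mathcal E))=O(Y^{-\delta_1})$ to (5.5). By Lemma 7, the second contributes $\lesssim Y^{-1}$. Together with (5.4), this proves the proposition. ∎

## 6. Conclusion

*Proof of Theorem 1.* There are three cases.

- If $P>\mathcal L^{-\eta}$, then $\Theta\le\mathcal L^{-\eta}$, and Proposition 6 applies.
- If $r>\mathcal L^{100}$, then $\Theta\ll\mathcal L^{-2\eta}$ because $P\gg1/\mathcal L$, and Proposition 6 applies.
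- Otherwise (5.1) holds, and Proposition 9 applies.

Since $\mathcal L\asymp\log Q$, the theorem follows with $\delta=\min(\eta\delta_2,\ \eta^2\delta_1/200)$. ∎

*Proof of Corollary 2.* Parts (1) and (3) are the case $\varphi=f$ of Theorem 1.

For part (2), let $\Psi_j$ be the component of $\Psi$ of weight $2j$. Then $\langle\Psi f_0,f_j\rangle=\langle\Psi_jf_0,f_j\rangle$ and $\|\Psi_j\|\ll(1+|j|)^{-2}\|\Psi\|_{C^3}$. For $|j|\le T$, Theorem 1 and polarization give
$$\langle\Psi_jf_0,f_j\rangle=1_{j=0}\,\mu(\Psi)+O\big(\|\Psi_j\|(\log T)^{-\delta}\big).$$
The terms with $|j|>T$ contribute $O(\|\Psi\|_{C^3}/T)$ trivially. Summing over $j$ completes the proof. ∎
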